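\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Db}{D^b_{\mathrm{coh}}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
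\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Categorical Torelli theorem over any field]{Categorical Torelli theorem for singular hypersurfaces over any field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\P^{n+1}$ be a hypersurface of degree $3\le d\le n+1$ over an arbitrary field. We prove that if $d$ does not divide $n+2$, then the Kuznetsov component $\mA_X$, as a triangulated category, determines $X$, and we describe all equivalences between such components. If $d$ divides $n+2$, the same holds for $\mA_X$ together with any one power of the rotation functor that is not a shift. For $d\ge5$ the singularities of $X$ are unrestricted; for cubics and quartics we impose a mild condition that holds in the smooth case. This extends results of Huybrechts--Rennemo, Pirozhkov, Lin--Rennemo--Zhang and Lin--Zhang on smooth hypersurfaces in characteristic zero.
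\end{abstract}

\maketitle

\section{Introduction}

A categorical Torelli theorem recovers a variety from a piece of its derived category. The model for such statements is the theorem of Bondal and Orlov \cite{BO}, which recovers a Fano variety from the whole category by recognizing the structure sheaves of points in it. For hypersurfaces of arbitrary dimension the known arguments go instead through the Jacobian ring, and they concern smooth hypersurfaces in characteristic zero. Here we return to the idea of recognizing a point, namely the vertex of the affine cone, and remove both restrictions.

Let $K$ be a field and let $X\subset\P^{n+1}_K$ be the subscheme defined by a nonzero form $f$ of degree $d$, where $3\le d\le n+1$. Whatever the singularities of $X$, there is a semiorthogonal decomposition
\[
\Db(X)=\langle\mA_X,\O_X,\O_X(1),\ldots,\O_X(n+1-d)\rangle,
\]
which defines the \emph{Kuznetsov component} $\mA_X$. Let $\pr\colon\Db(X)\to\mA_X$ be the left adjoint of the inclusion. The \emph{rotation functor} $\Phi_X=\pr(-\otimes\O_X(1))$ is an autoequivalence of $\mA_X$ with $\Phi_X^d\simeq[2]$. The present state of the Torelli problem is as follows.

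\begin{theorem}[\cite{HR,Pir,LZ1,LRZ,LZ2}]\label{thm:known}
Let $X,Y\subset\P^{n+1}_{\mathbb C}$ be smooth hypersurfaces of degree $3\le d\le n+1$, and let $F\colon\mA_X\to\mA_Y$ be a Fourier--Mukai equivalence. Then $X\simeq Y$ in each of the following cases:
\begin{itemize}
\item[(a)] $F$ commutes with the rotation functors at the dg-level;
\item[(b)] $d$ does not divide $n+2$;
\item[(c)] $d$ is sufficiently large.
\end{itemize}
\end{theorem}

Case (a) is due to Huybrechts and Rennemo \cite{HR} when $d\mid n+2$, and to Pirozhkov \cite{Pir} in general, apart from cubic surfaces and threefolds, which fall under (b). Case (b) was proved for cubic threefolds in \cite{BMMS}, by Lin and Zhang \cite{LZ1} when $d$ is prime to $n+2$, and by Lin, Rennemo and Zhang \cite{LRZ} except for quartics of dimension divisible by four. These quartics and case (c) were settled by Lin and Zhang \cite{LZ2}.

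For cubics and quartics our result requires the following condition.
\begin{equation}\tag{$*$}\label{star}
\parbox{0.8\textwidth}{The partial derivatives of $f$ have no common factor and span a vector space of dimension at least $n+1$.}
\end{equation}
It holds for smooth $X$ in every characteristic, since otherwise $f$ and its partial derivatives would have a common zero. In characteristic zero it says that $X$ is reduced and is not a cone with a positive-dimensional vertex.

\begin{theorem}[{= Theorem~\ref{thm:main}}]\label{thm:intro}
Let $K$ be any field and let $X,Y\subset\P^{n+1}_K$ be any hypersurfaces of degree $3\le d\le n+1$. If $d\le4$, assume that $X$ satisfies \eqref{star}. Let $F\colon\mA_X\to\mA_Y$ be a $K$-linear exact equivalence. Suppose that $d\nmid n+2$, or that $F\circ\Phi_X^e\simeq\Phi_Y^e\circ F$ for some integer $e$ not divisible by $d$. Then there is $g\in\mathrm{PGL}_{n+2}(K)$ with $g(X)=Y$, and
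\[
F\simeq\Phi_Y^i\circ g_*[j]\qquad\text{for some }i,j\in\Z.
\]
\end{theorem}

Thus cases (a) and (b) of Theorem~\ref{thm:known} hold in every characteristic, over fields that are not algebraically closed, and without dg-enhancements. For $d\ge5$ they hold even for reducible and nonreduced hypersurfaces.

\begin{remark}
We prove nothing about equivalences that ignore the rotation functor when $d\mid n+2$. In particular, we do not extend case (c). Some hypothesis is necessary in this range, since nonisomorphic cubic fourfolds can have equivalent Kuznetsov components \cite{Per}. We also do not know whether \eqref{star} is needed for the conclusion $X\simeq Y$. For quartics the proof does not use it if $n$ is odd or if $F$ commutes with the rotation functors themselves.
\end{remark}

The earlier proofs end by recovering $f$ from its Jacobian ideal. This step is not available in general: in characteristic $p$ dividing $d$, the forms $f$ and $f+h^p$ have the same partial derivatives. We use Orlov's description of $\mA_X$ by graded matrix factorizations and show that $F$ preserves the residue field $k$ of the affine cone, up to twist and shift. As in \cite{LZ1,LRZ}, the Serre functor shows that $F$ commutes with $\Phi^t$ for a proper divisor $t$ of $d$. It follows that all forms of degree $t$ act by zero on $F(k)$. This allows us to change the potential to zero without changing the dimensions of the self-extensions of $F(k)$. The resulting complex is rigid, hence invariant under all linear changes of coordinates, and a count of torus weights shows that it is a Koszul complex. Once $k$ is known, universal extensions produce the objects $\pr\O_X(-a)$, and the morphisms between them form the coordinate ring of $X$.

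Several ingredients are borrowed. The deformation in Lemma~\ref{lem:deformation} is a system of higher homotopies in the sense of Shamash and Eisenbud \cite{Eis}. The principle that rigid objects can be graded appears, for instance, in \cite{KMV}. The splitting argument in Lemma~\ref{lem:linear} is familiar from the study of generators of singularity categories (cf.\ \cite{Dyc}). The passage from line bundles to all objects in Section~\ref{sec:line} adapts the method of ample sequences of \cite{Orl97,BO}. Theorem~\ref{thm:known} is not used.

\smallskip
\textbf{Structure of the paper}. Section~\ref{sec:mf} collects the facts we need about matrix factorizations. Section~\ref{sec:rigid} contains the count of weights, and Section~\ref{sec:points} uses it to characterize the residue field. In Section~\ref{sec:line} we describe the equivalences that preserve the residue field. Theorem~\ref{thm:intro} is proved in Section~\ref{sec:main}.

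\smallskip
\textbf{Notation}. We put $N=n+2$ and $r=N-d\ge1$. Let $V$ be a vector space of dimension $N$, let $S=\mathrm{Sym}(V^\vee)=K[x_1,\ldots,x_N]$, and let $\m=S_{>0}$. We write $A=S/(f)$, so that $X=\mathrm{Proj}\,A$, and $k$ for the graded module $S/\m$. A star denotes the graded $K$-dual. All functors are $K$-linear. The symbols $D^{\le m}$, $D^{\ge m}$ and $\mH^j$ refer to the standard t-structure on $\Db(X)$.

\section{Matrix factorizations and the residue field}\label{sec:mf}

Let $R$ be a positively graded polynomial ring and let $W\in R_d$; we allow $W=0$. A \emph{matrix factorization} $E=(P,\delta)$ of $W$ consists of finitely generated graded free modules $P^j$ with $P^{j+2}=P^j(d)$ and of periodic maps $\delta\colon P^j\to P^{j+1}$ with $\delta^2=W$. The periodic maps between two factorizations form a complex $\cHom(E,E')$ of graded free $R$-modules. The homotopy category $\MF(W)$ is triangulated, and $(d)=[2]$ in it. We write
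\[
\Hom^j_l(E,E')=\Hom(E,E'(l)[j])=H^j(\cHom(E,E'))_l
\]
and call $dj+2l$ the \emph{charge} of this space. The periodicity $\Hom^{j+2}_l=\Hom^j_{l+d}$ preserves the charge.

A homogeneous element $y\in R$ \emph{kills} $E$ if multiplication by $y$ on $E$ is null-homotopic. The equation $\delta^2=W$ and its derivatives show that $W$ and its partial derivatives kill every object. We denote by $E/y$ the cone of $y\colon E(-\deg y)\to E$. The iterated cone $E/(y_1,\ldots,y_m)$ is the tensor product of $E$ with a Koszul complex. For a regular sequence there is therefore a quasi-isomorphism, natural in $G$,
\begin{equation}\label{eq:koszul object}
\cHom(G,E/(y_1,\ldots,y_m))\to\cHom(G,E)\otimes_RR/(y_1,\ldots,y_m).
\end{equation}

Let $D_{\mathrm{sg}}(A)$ be the bounded derived category of finitely generated graded $A$-modules modulo perfect complexes. The next theorem holds over any field and needs no smoothness.

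\begin{theorem}[{\cite[Th.~3.10, Th.~2.5 and its proof]{Orl09}}]
The functor $E\mapsto\mathrm{coker}(P^{-1}\to P^0)$ is an equivalence $\MF(f)\simeq D_{\mathrm{sg}}(A)$. The functor
\[
\sigma\colon\Db(X)\to D_{\mathrm{sg}}(A),\qquad E\mapsto\bigoplus_{m\ge1-r}\mathrm{R}\Gamma(X,E(m)),
\]
annihilates $\O_X,\ldots,\O_X(r-1)$ and restricts to an equivalence on $\mA_X$.
\end{theorem}

We identify these three categories. For $E\in\mA_X$ we have $\mathrm{R}\Gamma(E(1-r))=0$, so $\sigma(\Phi_XE)\simeq\sigma(E(1))\simeq\sigma(E)(1)$. Thus the rotation functor becomes the twist $(1)$, as observed in \cite{BFK}. If $M$ is a graded $A$-module, then $\Hom(E,M[j])$ is the $j$-th cohomology of $\Hom_S(P^{-\bullet},M)_0$, naturally in $E$ and $M$ \cite{Buc}.

Let $U\subset V$ be a subspace on which $f$ vanishes. Choose coordinates such that $U$ is cut out by $x_1,\ldots,x_c$, let $\theta_i$ be the dual basis of $V/U$, and write $f=\sum_{i\le c}x_iw_i$. The module $M_U=S/(x_1,\ldots,x_c)$ is represented by the Koszul factorization $S\otimes\Lambda(e_1,\ldots,e_c)$ with $\delta=\sum(x_i\iota_i+w_ie_i\wedge)$, where $\iota_i$ is the contraction dual to $e_i$. Hence $\Hom^j_l(M_U,M)$ is the cohomology of the complex with terms and differential
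\begin{equation}\label{eq:tate}
\bigoplus_{p+2s=j}\Lambda^p(V/U)\otimes M_{l+p+ds},\qquad\sum_i(\theta_i\wedge)\otimes x_i+\sum_i\iota_{x_i}\otimes w_i.
\end{equation}
Here $s$ runs over $\Z$. The terms with $s\ge0$ form the subcomplex that computes $\Ext_A(M_U,M)_l$ from the Tate resolution \cite{Tate}, and its inclusion induces the canonical map to morphisms in $D_{\mathrm{sg}}(A)$.

\begin{lemma}\label{lem:ext k}
We have $\Hom^p_{-p}(k,k)=\Lambda^pV$, and composition is the wedge product up to sign. Up to periodicity, all other spaces $\Hom^j_l(k,k)$ vanish. The charge of $\Lambda^pV$ is $(d-2)p$.
\end{lemma}

\begin{proof}
For $U=0$ and $M=k$ the differential in \eqref{eq:tate} is zero, which gives the spaces. Write $w_i=\sum w_{ij}x_j$. The operators $\iota_i-\sum_jw_{ij}e_j\wedge$ are closed and represent the classes $\theta_i\in\Ext^1_A(k,k)=V$. Since $d\ge3$, they are congruent to $\iota_i$ modulo $\m$. This gives the products, and shows that the identifications do not depend on the $w_i$.
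\end{proof}

\begin{lemma}\label{lem:linear}
Let $E\in\MF(f)$ be killed by all linear forms, and let $\Hom(E,E)=K$. Then $E\simeq k(l)[j]$ for some $l$ and $j$.
\end{lemma}

\begin{proof}
We have $E/x_1\simeq E\oplus E(-1)[1]$, and this object is again killed by all linear forms. By induction $E$ is a direct summand of $E/(x_1,\ldots,x_N)$. After removing contractible summands we may assume $\delta\equiv0$ modulo $\m$. Then \eqref{eq:koszul object} and the Yoneda lemma identify $E/(x_1,\ldots,x_N)$ with a finite sum of objects $k(l)[j]$. So $\id_E$ is a sum of endomorphisms, each factoring through one of these objects. One of them is a nonzero scalar, and since $\Hom(k,k)=K$, its two factors are isomorphisms.
\end{proof}

Let $\mT_X\subset\MF(f)$ be the full subcategory of objects killed by a power of $\m$.

\begin{lemma}\label{lem:serre}
An object $E$ lies in $\mT_X$ if and only if $\bigoplus_j\Hom(E,E[j])$ is finite-dimensional. The functor $(-N)[N]$ is a Serre functor of $\mT_X$.
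\end{lemma}

\begin{proof}
If the sum is finite-dimensional, then $\Hom^0_{jd}(E,E)=0$ for large $j$, so $\m^{jd}$ kills $E$. Conversely, if $E\in\mT_X$, then the cohomology modules of $\cHom(E,E)$ have finite length.

The second claim is a form of Auslander's duality (see \cite{Buc}). For $E,E'\in\mT_X$ the complex $\cHom(E,E')$ becomes contractible when any $x_i$ is inverted. Tensoring with the \v{C}ech complex shows that it is naturally quasi-isomorphic to its tensor product with $H^N_\m(S)[-N]=S^*(N)[-N]$. It is also the $S$-dual of $\cHom(E',E)$. Hence $\Hom(E,E')\simeq\Hom^N_{-N}(E',E)^*$.
\end{proof}

The next lemma is the only place where \eqref{star} is used.

\begin{lemma}\label{lem:bivector}
If $X$ satisfies \eqref{star}, then every natural transformation $\eta\colon\id\to(d-2)$ of endofunctors of $\mT_X$ vanishes on all the objects $k(l)$.
\end{lemma}

\begin{proof}
After conjugating by a twist we may take $l=0$. Put $\beta=\eta_k\in\Hom^0_{d-2}(k,k)=\Lambda^2V$. We claim that
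\begin{equation}\label{eq:bivector}
v\wedge\iota_{df(v)}\beta=0
\end{equation}
for every vector $v$ over a finite Galois extension $K'/K$ with $f(v)=0$ and $df(v)\ne0$.

First let $K'=K$ and $U=Kv$. The module $M_U$ lies in $\mT_X$, since it is killed by the equations of $U$ and by the partial derivatives of $f$. Let $\pi\colon M_U\to k$ be the projection. It lifts to the inclusion of Koszul factorizations, so $\beta\circ\pi$ is the image $\bar\beta$ of $\beta$ in $\Hom^0_{d-2}(M_U,k)=\Lambda^2(V/U)$. By naturality $\beta\circ\pi=\pi\circ\xi$ for some $\xi\in\Hom^0_{d-2}(M_U,M_U)$. In \eqref{eq:tate} the class $\xi$ is represented by a cocycle in $(M_U)_{d-2}\oplus\Lambda^2(V/U)$ with second component $\bar\beta$. The forms $x_1,\ldots,x_{N-1}$ act by zero on $M_U$, and $w_i(v)=\partial_if(v)$. So the cocycle condition reads $\iota_{df(v)}\bar\beta=0$, which is \eqref{eq:bivector}.

In general, apply naturality to the map $M_{K'v}\to K'\otimes k$ regarded as a map of $A$-modules. On its target $\eta$ acts by $\id\otimes\beta$. After extension of scalars to $K'$ this map becomes the direct sum of the Galois conjugates of $\pi$. Taking a diagonal component gives an equality $\beta\circ\pi=\pi\circ\xi$ over $K'$, and the same argument applies.

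By \eqref{star} the scheme $X$ is geometrically reduced, so the points just considered are dense in it. Let $q_i\in S_{d-1}$ be the components of $\iota_{df}\beta$. Then $x_iq_j-x_jq_i=c_{ij}f$ with $c_{ij}\in K$. For three distinct indices this gives $c_{ij}x_m+c_{jm}x_i+c_{mi}x_j=0$. Hence all $c_{ij}$ vanish, and $q_i=hx_i$ for some $h\in S_{d-2}$. If $h\ne0$, the $q_i$ are linearly independent, so the matrix $\beta$ is invertible and $h$ divides all partial derivatives of $f$, contrary to \eqref{star}. Thus $h=0$, and the columns of $\beta$ are linear relations between the partial derivatives. By \eqref{star} the alternating matrix $\beta$ has rank at most one, so it is zero.
\end{proof}

\section{Rigid complexes of finite length}\label{sec:rigid}

In this section the potential is zero. We give $S$ its usual $\Z^N$-grading and refer to multidegrees as \emph{weights}. We write $|\lambda|$ for the sum of the coordinates of a weight $\lambda$, and $\varepsilon_J$ for the indicator vector of $J\subset\{1,\ldots,N\}$.

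\begin{lemma}\label{lem:weights}
Let $C$ be a bounded complex of finitely generated $\Z^N$-graded free $S$-modules whose total cohomology $H$ is nonzero and finite-dimensional. Suppose that for each permutation $\tau$ of the variables the complex $\tau^*C$ is quasi-isomorphic to $C$, up to a translation of the weights. If $0<2t<N$ and
\[
\sum_{|\lambda|=-t}\dim\Ext^t_S(C,C)_\lambda\le\binom Nt,
\]
then $\dim H=1$.
\end{lemma}

\begin{proof}
Translate the weights of $C$ by a rational vector so that the barycenter of the weights of $H$ is zero. Then $\tau^*C\simeq C$ with no translation. In particular, the weights of $H$ and of $\Ext^t_S(C,C)$ are stable under permutations.

For a set of indices $I$ put $\bar S=K[x_i:i\notin I]$. The Koszul resolution of $S$ over $S\otimes_{\bar S}S$ gives a finite filtration of $\RHom_S(C,C)_\lambda$ with quotients
\begin{equation}\label{eq:filtration}
\RHom_{\bar S}(C,C)_{\lambda+\varepsilon_J}[-|J|],\qquad J\subset I.
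\end{equation}
Over $\bar S$ the complex $C$ is the direct sum of its slices $C_\nu$, obtained by fixing the coordinates $\nu$ of the weight that are indexed by $I$. A slice is acyclic unless $\nu$ comes from a weight of $H$.

Take $I=\{1,\ldots,2t\}$ and define $\alpha(\lambda)=(\lambda_i-\lambda_{t+i})_{1\le i\le t}$, an element of $\mathbb Q^t$ with the lexicographic order. Let $\alpha_0$ be the maximum of $\alpha$ on the weights of $H$. Its coordinates are nonnegative, since otherwise a transposition $(i,t+i)$ would increase it. Let $\tau$ be the product of these $t$ transpositions. Applying $\tau$ shows that the minimum of $\alpha$ is $-\alpha_0$. Hence $\alpha\le2\alpha_0$ on the weights of $\Ext^\bullet_{\bar S}(C,C)$.

Choose a slice $C_\nu$ that is not acyclic and has $\alpha(\nu)=\alpha_0$. Since $\tau$ acts trivially on $\bar S$, the isomorphism $\tau^*C\simeq C$ gives an isomorphism $C_{\tau\nu}\simeq C_\nu$ in the derived category of $\bar S$-modules. This is a nonzero element of $\Ext^0_{\bar S}(C,C)$ of weight $(\alpha_0,-\alpha_0,0,\ldots,0)$. Put
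\[
J_0=\{t+1,\ldots,2t\},\qquad\lambda=(\alpha_0,-\alpha_0,0,\ldots,0)-\varepsilon_{J_0}.
\]
For $J\ne J_0$ we have $\alpha(\lambda+\varepsilon_J)>2\alpha_0$, so the corresponding quotient \eqref{eq:filtration} is acyclic. Therefore $\Ext^t_S(C,C)_\lambda\ne0$. The weight $\lambda$ has $|\lambda|=-t$, exactly $t$ negative coordinates, and at least one zero coordinate. If $\alpha_0\ne0$, it also has a positive coordinate. Then its orbit under permutations has more than $\binom Nt$ elements, a contradiction.

So $\alpha_0=0$. Thus $\alpha$ vanishes on all weights of $H$, and by symmetry these weights are multiples of $(1,\ldots,1)$. Now take $I=\{1,\ldots,N\}$, so that $\bar S=K$, and take $\lambda=-\varepsilon_J$ with $|J|=t$. As $0<t<N$, only the quotient \eqref{eq:filtration} indexed by this $J$ has cohomology. Hence $\Ext^t_S(C,C)_\lambda$ is the space of linear endomorphisms of $H$ that preserve weight and cohomological degree. Its dimension is at least $\dim H$. Summing over $J$ gives $\dim H\le1$.
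\end{proof}

A bounded complex $C$ of finitely generated graded free $S$-modules defines a factorization $\widehat C=\bigoplus_sC(ds)[-2s]$ of the zero potential, and
\begin{equation}\label{eq:fold}
\Hom^j_l(\widehat C,\widehat{C'})=\bigoplus_s\Ext^{j-2s}_S(C,C')_{l+ds}.
\end{equation}

\begin{proposition}\label{prop:zero potential}
Let $K$ be algebraically closed and $0<2t<N$. Let $E$ be a matrix factorization of $0\in S_d$ killed by a power of $\m$. Suppose that
\[
\Hom^0_0(E,E)=K,\qquad\Hom^1_0(E,E)=0,\qquad\dim\Hom^t_{-t}(E,E)\le\binom Nt.
\]
Then $E\simeq\widehat C$, where $C$ is a free resolution of $k$ up to twist and shift.
\end{proposition}

\begin{proof}
Write $E=(P,\delta)$ and let $Z$ be the affine scheme of all periodic differentials on $P$. The smooth algebraic group $G=\mathrm{Aut}(P^0)\times\mathrm{Aut}(P^1)$ acts on $Z$. The vanishing of $\Hom^1_0(E,E)$ says that the map $\mathrm{Lie}\,G\to T_\delta Z$ is surjective, so the orbit $G\delta$ is open. After a choice of bases in $P$, the action extends to $G\rtimes\mathrm{GL}(V)$. The elements $\gamma\in\mathrm{GL}(V)$ with $\gamma\delta\in G\delta$ form an open subgroup, which must be the whole group. Thus $\gamma^*E\simeq E$ for all $\gamma$.

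In particular, the reduced stabilizer of $\delta$ in $G\rtimes T$ surjects onto the diagonal torus $T$. Some torus $T'$ in this stabilizer then surjects onto $T$ \cite[Prop.~11.14]{Bor}. The character group of $T'$ contains $\Z^N$ and grades $P$, compatibly with the grading of $S$, and $\delta$ has weight zero. The cosets of $\Z^N$ decompose $E$ into a direct sum. Since $\Hom(E,E)=K$, all summands but one are contractible, and we discard them. After a translation the weights lie in $\Z^N$.

For an element of $P^j$ of degree $l$ and weight $\lambda$, consider the integer $l-|\lambda|$. It is preserved by $\delta$ and by the $x_i$, and the periodicity changes it by $d$. As before, we may assume that only one residue class modulo $d$ occurs, and after another translation that this class is zero. The elements with $l=|\lambda|$ then form a bounded complex $C$ of finitely generated $\Z^N$-graded free modules with $E=\widehat C$. Its cohomology is nonzero and finite-dimensional.

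Let $\tau$ be a permutation. The space $\Hom(\tau^*E,E)$ is one-dimensional and is spanned by an isomorphism. By \eqref{eq:fold} this isomorphism is homogeneous, so it comes from a quasi-isomorphism $\tau^*C\to C[-2s]$ of some weight. Both $C$ and $\tau^*C$ have cohomology in the same degrees, so $s=0$. Now Lemma~\ref{lem:weights} applies, by \eqref{eq:fold} again.
\end{proof}

\section{Point objects}\label{sec:points}

Fix a positive divisor $t$ of $d$ with $t<d$. Note that $2t\le d<N$.

\begin{definition}\label{def:point}
An object $E\in\MF(f)$ is a \emph{$t$-point} if
\begin{itemize}
\item[(a)] every form of degree $t$ kills $E$;
\item[(b)] $\dim\Hom^j_l(E,E)=\dim\Hom^j_l(k,k)$ for all $j$ and all $l$ divisible by $t$;
\item[(c)] there are isomorphisms $\Hom^{it}_{-it}(E,E)\simeq\Lambda^{it}V$, $i\ge0$, under which composition is the wedge product up to sign.
\end{itemize}
\end{definition}

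We will show that every $t$-point is the residue field up to twist and shift. Let $z_1,\ldots,z_m$ be a basis of $S_t$, and let $R=S[a_1,\ldots,a_m]$ with $\deg a_\mu=d-t$. We regard the $a_\mu$ as coordinates on $S_t$.

\begin{lemma}\label{lem:deformation}
Let $K$ be algebraically closed, let $t\ge2$, and let $E=(P,\delta)$ be a $t$-point. Then $\delta$ extends to a matrix factorization $\delta(a)$ of $f+\sum a_\mu z_\mu$ on $P\otimes_SR$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We construct $\delta(a)=\delta+\delta_1+\delta_2+\cdots$, with $\delta_i$ of order $i$ in $a$, whose square is
\[
W=f+\sum a_\mu z_\mu+Q(a)
\]
for a quadratic form $Q$ on $S_t$ that vanishes unless $d=2t$. Take $\delta_1=\sum a_\mu h_\mu$, where $h_\mu$ is a null-homotopy for $z_\mu$. Suppose that $i\ge2$ and that the equation holds in orders less than $i$. Since $\delta+\cdots+\delta_{i-1}$ commutes with its square, the expression $\sum_{0<j<i}\delta_j\delta_{i-j}$ commutes with $\delta$. Its coefficients define classes in $\Hom^2_{-i(d-t)}(E,E)$, a space of charge $2d-2i(d-t)\le0$. If the charge is negative, the space vanishes by (b) and Lemma~\ref{lem:ext k}, and we can choose $\delta_i$. The charge is zero only if $i=2$ and $d=2t$. In that case the classes are scalars; they define $Q$, and again we can choose $\delta_2$. For degree reasons $\delta_i=0$ for large $i$.

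It remains to prove that $Q=0$ when $d=2t$.

\emph{Step 2.} Fix $c\in S_t$ and substitute $a=uc$, where $u$ is a variable of degree $t$. We claim that no power of $u$ kills the factorization $\delta(uc)$ over $S[u]$. Let $\mathcal E$ be the part of its endomorphism dg-algebra in internal degrees divisible by $t$, and put $H_i=H^\bullet(\mathcal E/u^i)$. So $H_1=\bigoplus_{j,\,t\mid l}\Hom^j_l(E,E)$. There are long exact sequences
\[
\cdots\to H_1\xrightarrow{u^i}H_{i+1}\to H_i\xrightarrow{\partial_i}H_1\to\cdots,
\]
and it suffices to show that all $\partial_i$ vanish, for then $u^i\cdot\id\ne0$ in $H_{i+1}$.

Suppose that $\partial_1,\ldots,\partial_{i-1}$ vanish. Then $H_i\to H_1$ is surjective. Its kernel is the image of $u\colon H_{i-1}\to H_i$, and this image lifts to $H_{i+1}$ because $H_i\to H_{i-1}$ is surjective. So $\partial_i$ factors through $H_1$. By the Leibniz rule it defines an odd derivation $\partial$ of $H_1$, which changes the charge by $d-2it\le0$.

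By Lemma~\ref{lem:ext k} and (b), $\partial$ maps $\Lambda^tV$ to a space $\Lambda^pV$ with $t\mid p$, $p\le t$ and $p\not\equiv t$ modulo $2$, or to zero. Hence, up to periodicity, $\partial\omega=\varphi(\omega)\cdot\id$ for a linear form $\varphi$ on $\Lambda^tV$. Let $\omega\ne0$ be decomposable. As $2\le t<N$, there is $\omega'\in\Lambda^tV$ independent of $\omega$ with $\omega\wedge\omega'=0$. Then $\varphi(\omega)\omega'\pm\varphi(\omega')\omega=0$, so $\varphi(\omega)=0$. Thus $\varphi=0$. Since $\Lambda^tV$ generates $H_1$ up to periodicity, $\partial=0$. This proves the claim.

\emph{Step 3.} The polynomial $W$ and its partial derivatives in $x$ and $a$ kill $\delta(a)$. After the substitution $a=uc$ they generate a homogeneous ideal of $S[u]$ that kills $\delta(uc)$, and hence contains no power of $u$. This ideal therefore has a zero with $u=1$. Let $B$ be the polar form of $Q$, and let $\mathrm{ev}_v\in S_t^*$ be evaluation at $v$. We have shown that for every $c\in S_t$ there is $v\in V$ with
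\[
f(v)+c(v)+Q(c)=0,\qquad df(v)+dc(v)=0,\qquad\mathrm{ev}_v=-B(c,-).
\]

Suppose that $B\ne0$. By the third equation the image of $B\colon S_t\to S_t^*$ lies in the cone over the Veronese variety. This variety contains no lines, as $t\ge2$. So the image is spanned by a single $\mathrm{ev}_{v_0}$, and the kernel of $B$ consists of the forms vanishing at $v_0$. Let $c$ run over the affine space of solutions of $B(c,-)=-\mathrm{ev}_{v_0}$. Then $v=\zeta v_0$ with $\zeta^t=1$, and the second equation allows only finitely many values of $dc(v_0)$. This is impossible, since $dc(v_0)$ is a nonconstant affine function of $c$.

Hence $B=0$. The third equation now gives $v=0$, and the first gives $Q(c)=0$.
\end{proof}

\begin{theorem}\label{thm:points}
Every $t$-point $E\in\MF(f)$ is isomorphic to $k(l)[j]$ for some $l$ and $j$.
\end{theorem}

\begin{proof}
For $t=1$ this is Lemma~\ref{lem:linear}. Let $t\ge2$, so that $d\ge4$. By the same lemma it suffices to prove that $\Hom^0_1(E,E)=0$. For this we may assume that $K$ is algebraically closed.

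Let $\mathbf E=(P\otimes_SR,\delta(a))$ be the factorization of $W=f+\sum a_\mu z_\mu$ from Lemma~\ref{lem:deformation}. Write $f=-\sum b_\mu z_\mu$ with $b_\mu\in S_{d-t}$. Substituting $a_\mu=b_\mu$ gives a factorization $E_0=(P,\delta(b))$ of the zero potential over $S$.

Each $z_\mu=\partial W/\partial a_\mu$ kills every object of $\MF(W)$. In particular, $\m^t$ kills $E_0$. Since $d-t\ge t$, each $b_\mu$ also kills every object $G$ of $\MF(W)$, and so $G/(a_\mu-b_\mu)\simeq G/a_\mu$. By induction
\[
\mathbf E/(a_1-b_1,\ldots,a_m-b_m)\simeq\mathbf E/(a_1,\ldots,a_m).
\]
Both sequences are regular. Applying $\Hom^j_l(\mathbf E,-)$ and \eqref{eq:koszul object}, we obtain
\[
\Hom^j_l(E_0,E_0)\simeq\Hom^j_l(E,E)\qquad\text{for all }j,l\in\Z.
\]
As $d\ge4$, Lemma~\ref{lem:ext k} gives $\Hom^1_0(k,k)=0$. So by (b) the object $E_0$ satisfies the hypotheses of Proposition~\ref{prop:zero potential}. By \eqref{eq:fold},
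\[
\Hom^0_1(E,E)\simeq\bigoplus_s\Ext^{-2s}_S(k,k)_{1+ds}.
\]
The space $\Ext^p_S(k,k)$ lies in degree $-p$, so a nonzero summand would require $(d-2)s=-1$. This is impossible for $d\ge4$.
\end{proof}

\section{Negative line bundles}\label{sec:line}

Let $\mL_X$ be the full subcategory of line bundles $\O_X(-a)$ with $a\ge1$. It is contained in the category $\mC$ of coherent sheaves $C$ such that $H^j(C(-i))=0$ for $j<n$ and $0\le i<r$.

\begin{lemma}\label{lem:projection}
For $C\in\mC$ the cone of $C\to\pr C$ lies in $D^{\ge1}$. Consequently, $\pr$ is fully faithful on $\mC$.
\end{lemma}

\begin{proof}
The functor $\pr$ is a composition of $r$ left mutations. Suppose that for all $0\le i<r$ the complex $\RHom(\O_X(i),M)$ has no cohomology in degrees less than $s$. Let $M'$ be the cone of $\RHom(\O_X(i_0),M)\otimes\O_X(i_0)\to M$ for one such $i_0$. Then the cone of $M\to M'$ lies in $D^{\ge s-1}$, and $M'$ satisfies the same hypothesis with $s-1$ in place of $s$. We start with $s=n$, and $n-r=d-2\ge1$. The second claim follows by adjunction.
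\end{proof}

\begin{proposition}\label{prop:reconstruction}
Let $Y\subset\P(V)$ be another hypersurface of degree $d$. Let $F\colon\mA_X\to\mA_Y$ be an exact equivalence with $F(k(l))\simeq k(l)$ for all $l$. Then there is $g\in\mathrm{PGL}(V)$ with $g(X)=Y$ such that the functors $F\circ\pr$ and $g_*\circ\pr$ are isomorphic on $\mL_X$.
\end{proposition}

\begin{proof}
For $a\ge1$ put $I_a=(A^*(-a))_{\ge1}$, so that $I_1=k(-1)$. The complex defining $\sigma(\O_X(-a))$ has two cohomology modules: the free module $A(-a)$ in degree $0$ and, by Serre duality, $I_a(r)$ in degree $n$. So $\pr\O_X(-a)$ corresponds to $I_a(r)[-n]$.

The module $A^*(-a)$ is graded injective, with socle in degree $a$. Hence $\Ext^1_A(k,I_a)_0=(A_a)^*$, and
\[
0\to I_a\to I_{a+1}(1)\to(A_a)^*\otimes k\to0
\]
is the universal extension. Consider \eqref{eq:tate} for $U=0$, $M=I_a$ and $l=0$. The terms with $s<0$ and $j\le1$ involve components of $I_a$ of degree $j+(d-2)s\le0$, so they vanish. Thus $\Ext^1_A(k,I_a)_0=\Hom(k,I_a[1])$, and there is an exact triangle
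\[
I_{a+1}(1)\to\Hom(k,I_a[1])\otimes k\xrightarrow{\mathrm{ev}}I_a[1].
\]
These triangles and their twists exist for $Y$ as well. By induction on $a$, the functor $F$ takes each $I_a(l)$ to the corresponding object for $Y$. So we can choose isomorphisms $F(\pr\O_X(-a))\simeq\pr\O_Y(-a)$.

By Lemma~\ref{lem:projection} they define an isomorphism of categories $\mL_X\simeq\mL_Y$. Let $\gamma_a$ be the automorphism it induces on $\Hom(\O(-a-1),\O(-a))=V^\vee$. Since $d\ge3$, for linear forms $x$ and $y$ the equality
\[
\gamma_a(x)\gamma_{a+1}(y)=\gamma_a(y)\gamma_{a+1}(x)
\]
holds in $S_2$. By unique factorization $\gamma_{a+1}(x)$ is proportional to $\gamma_a(x)$ for each $x$, so $\gamma_{a+1}$ is a multiple of $\gamma_a$. Rescaling the chosen isomorphisms successively, we make all $\gamma_a$ equal. Then the isomorphism $\mL_X\simeq\mL_Y$ is given on all morphisms by one linear change of variables. This change of variables identifies the homogeneous coordinate rings of $X$ and $Y$, and defines $g$.
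\end{proof}

\begin{proposition}\label{prop:extension}
Let $F$ be an exact autoequivalence of $\mA_X$ such that $F\circ\pr$ and $\pr$ are isomorphic on $\mL_X$. Then $F\simeq\id$.
\end{proposition}

\begin{proof}
Regard $\Psi=F\circ\pr$ as an endofunctor of $\Db(X)$. For $L\in\mL_X$ let $\eta_L$ be the composition $L\to\pr L\simeq\Psi L$. For $E\in\mA_X$, and by Lemma~\ref{lem:projection} also for $E=C[j]$ with $C\in\mC$ and $j\le0$, the map
\begin{equation}\label{eq:yoneda}
\Hom(L,E)\to\Hom(L,\Psi E),\qquad u\mapsto\Psi(u)\circ\eta_L,
\end{equation}
is bijective. Recall that $\Hom(\O_X(-a),E[j])=H^0(\mH^j(E)(a))$ for $a\gg0$. It is therefore enough to extend $\eta$ to a natural transformation $\id\to\Psi$ compatible with shifts: by \eqref{eq:yoneda} it will be an isomorphism on $\mA_X$.

Let $C\in\mC$. By \eqref{eq:yoneda} we have $\Psi C\in D^{\ge0}$, and the graded modules of sections of $C$ and $\mH^0(\Psi C)$ are isomorphic in positive degrees. So there is a unique $\eta_C\colon C\to\Psi C$ with $\eta_C\circ u=\Psi(u)\circ\eta_L$ for all $u\colon L\to C$. This extends $\eta$ to $\mC$.

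Call an exact triangle $E_1\to L\to E\xrightarrow{\partial}E_1[1]$ a \emph{presentation} of $E\in D^{\le0}$ if $L$ is a finite sum of copies of some $\O_X(-a)\in\mL_X$, the map $L\to\mH^0(E)$ is surjective, and $\Hom(E,\Psi L)=0$. By Lemma~\ref{lem:projection} the last group is $\Hom(\mH^0(E),L)$, so presentations exist for all $a\gg0$. Given $\eta_{E_1}$, there is at most one morphism $\eta_E$ with
\begin{equation}\label{eq:presentation}
\Psi(\partial)\circ\eta_E=\eta_{E_1}[1]\circ\partial.
\end{equation}
If $\eta$ is natural with respect to $E_1\to L$, one exists: complete $(\eta_{E_1},\eta_L)$ to a morphism of triangles.

Let $\mD_m$ consist of the objects $E\in D^{\le0}\cap D^{\ge-m}$ with $H^j(E(-i))=0$ for $j<n-m$ and $0\le i<r$. These categories increase from $\mD_0=\mC$ and exhaust $D^{\le0}$. In a presentation of $E\in\mD_m$ we have $E_1\in\mD_{\max(m-1,0)}$. We show by induction that $\eta$ extends to a natural transformation on $\mD_m$ that satisfies \eqref{eq:presentation} for all presentations. For $m=0$, the morphism $\eta_E$ and the one obtained by completing triangles agree on $L$. They are equal because $\Hom(E_1[1],\Psi E)=0$.

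For $m\ge1$ each presentation of $E\in\mD_m$ defines a candidate for $\eta_E$ by \eqref{eq:presentation}. Let $u\colon E\to E'$ be a morphism in $\mD_m$, and take any presentation $E_1'\to L'\to E'$ with $\Hom(E,\Psi L')=0$. For a presentation of $E$ with $a\gg0$ we have $\Hom(L,E_1'[1])=0$, so $u$ extends to a morphism of triangles. Naturality on $\mD_{m-1}$ then gives
\[
\Psi(\partial')\circ(\eta_{E'}\circ u-\Psi(u)\circ\eta_E)=0,
\]
and hence $\eta_{E'}\circ u=\Psi(u)\circ\eta_E$. For $u=\id$ this compares any two presentations with a third, so $\eta_E$ is well defined. For general $u$ it proves naturality, and the induction is complete.

Finally, the presentation of $E[1]$ with $L=0$ shows that $\eta_{E[1]}=\eta_E[1]$ for $E\in D^{\le0}$. So $\eta$ extends by shifts to all of $\Db(X)$.
\end{proof}

\section{Rotation functors and equivalences}\label{sec:main}

We can now put the pieces together.

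\begin{theorem}[{= Theorem~\ref{thm:intro}}]\label{thm:main}
Let $X,Y\subset\P(V)$ be hypersurfaces of dimension $n$ and degree $3\le d\le n+1$ over a field $K$. If $d\le4$, assume that $X$ satisfies \eqref{star}. Let $F\colon\mA_X\to\mA_Y$ be an exact equivalence. Suppose that $d\nmid n+2$, or that $F\circ\Phi_X^e\simeq\Phi_Y^e\circ F$ for some $e$ not divisible by $d$. Then $F\simeq\Phi_Y^i\circ g_*[j]$ for some integers $i,j$ and some $g\in\mathrm{PGL}(V)$ with $g(X)=Y$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:serre} the functor $F$ restricts to an equivalence $\mT_X\simeq\mT_Y$. The integers $l$ such that $F\circ(l)\simeq(l)\circ F$ on $\mT_X$ form a subgroup $t\Z$ of $\Z$. It contains $d$ because $(d)=[2]$. It contains $N$ because equivalences commute with Serre functors. By assumption it is not contained in $d\Z$, so we may take $t$ to be a positive divisor of $d$ with $t<d$.

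We claim that $E=F(k(l))$ is a $t$-point for every $l$. Conditions (b) and (c) of Definition~\ref{def:point} follow from Lemma~\ref{lem:ext k}, since $F$ commutes with $(t)$ and $[1]$. By the same lemma $\Hom^0_t(k,k)$ vanishes unless $d-2$ divides $t$. So (a) is automatic unless $(d,t)$ is $(3,1)$ or $(4,2)$. In these two cases $t=d-2$. Multiplication by a form of degree $t$ is then a natural transformation $\id\to(d-2)$ on $\mT_Y$. We transport it to $\mT_X$, where it vanishes on $k(l)$ by Lemma~\ref{lem:bivector}. This proves the claim.

By Theorem~\ref{thm:points} each object $E_i=F(k(-i)[i])$ is a twist and shift of $k$. Since $\Hom(E_i,E_{i+1})\simeq V$, Lemma~\ref{lem:ext k} gives $E_{i+1}\simeq E_i(-p_i)[p_i]$ with $p_i\ge1$. On the other hand,
\[
E_{i+d}\simeq E_i[d-2]=E_i(-d)[d].
\]
Nonzero morphisms between twists and shifts of $k$ have nonnegative charge, so isomorphisms have charge zero. Therefore $p_i+\cdots+p_{i+d-1}=d$, and all $p_i$ equal $1$.

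After composing $F$ with a power of $\Phi_Y$ and a shift, we thus have $F(k(l))\simeq k(l)$ for all $l$. Proposition~\ref{prop:reconstruction} provides $g$, and Proposition~\ref{prop:extension} shows that $g_*^{-1}\circ F\simeq\id$.
\end{proof}

\begin{corollary}
Let $X$ be as in Theorem~\ref{thm:main}, with $d\nmid n+2$, and let $\mathrm{Lin}(X)\subset\mathrm{PGL}(V)$ be its stabilizer. The group of isomorphism classes of exact autoequivalences of $\mA_X$ is
\[
\mathrm{Lin}(X)\times\Z^2/\Z(d,-2),
\]
where $(g,i,j)$ acts by $\Phi_X^i\circ g_*[j]$.
\end{corollary}

\begin{proof}
The three kinds of functors commute, and by Theorem~\ref{thm:main} they generate the group. Suppose that $\Phi_X^i\circ g_*[j]\simeq\id$. Then $k(i)[j]\simeq k$, so $(i,j)\in\Z(d,-2)$ by Lemma~\ref{lem:ext k}. Hence $g_*\simeq\id$, and $g$ acts on $\Hom(\pr\O_X(-2),\pr\O_X(-1))=V^\vee$ by a scalar. So $g=1$.
\end{proof}

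\end{document}
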